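\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cY}{\mathcal Y}
\newcommand{\jt}{\langle t\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}

\title{Global in time Cauchy--Born approximation\\ for nonlinear elastic waves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider Newton's equations for a stable 3-D anharmonic crystal with lattice spacing $\ve$. We assume isotropic elastic moduli, the null condition and a generic condition on the dispersion. For macroscopic data that are small independently of $\ve$, we prove that the atoms remain in the elastic regime for all time, and that their strains and velocities converge to those of nonlinear elastodynamics uniformly on $0\le t<\infty$.\\
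\emph{keywords}: Elastic waves; Cauchy--Born rule; null condition; lattice dispersion.
\end{abstract}

\section{Introduction}
In a crystal with lattice spacing $\ve$, the displacement of the atoms obeys Newton's equations
\begin{equation}\label{at}
\partial_t^2u^\ve=\dv_\ve V'(\nabla_\ve u^\ve).
\end{equation}
On the macroscopic scale the same solid is described by the quasilinear system
\begin{equation}\label{cb}
\partial_t^2u=\dv W'(\nabla u),
\end{equation}
where the stored energy $W$ is obtained from the interatomic potential $V$ by the Cauchy--Born rule. Both equations are written out in Section 1.2. The status of elasticity with respect to atomistic models is one of the open problems listed by Ball \cite{Ball}.

Convergence of \eqref{at} to \eqref{cb} for short times was proved by E and Ming \cite{EM} and, for general many-body potentials, by Ortner and Theil \cite{OT}. See \cite{BLL} for 1-D models. The strongest result known to us is that of Braun \cite{Br}, which allows boundaries, large deformations, and any bounded time interval on which the continuum solution is smooth and atomistically stable. For a linear lattice, Schweizer and Theil \cite{ST} reached times of order $\ve^{-2}$ and identified the dispersive correction that appears there.

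For \eqref{cb} itself, the behavior of small solutions in 3-D isotropic media is well understood. John \cite{J} showed that singularities form in general. Agemi \cite{Ag} and Sideris \cite{Si} obtained global solutions under the null condition, and Zha \cite{Z} proved that these solutions scatter.

The nonlinear convergence results above keep the time interval fixed as $\ve\to0$. They leave open whether the crystal follows a global elastic wave forever, or whether the wave eventually concentrates at the atomic scale and leaves the elastic regime. Conservation of energy does not decide this, because a wave of amplitude $\delta$ carries about $\delta^2\ve^{-3}$ times the energy needed to break a bond. Nor can one simply continue the comparison with \eqref{cb}. The consistency error is of order $\ve^2$ per unit time, while control of the strain requires an error $o(\ve^{3/2})$ in the energy norm.

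Here we answer this question for crystals with isotropic moduli under the null condition. We construct a global approximate solution of \eqref{at} whose total residual is almost $O(\ve^2)$ and whose second derivatives have $L^1_tL^\infty_x$ norm $O(\delta\log(1/\ve))$. A relative energy estimate in the manner of Dafermos \cite{Da} then loses only a factor $\ve^{-C\delta}$. The construction uses the vector fields of \cite{KS,Si} and a normal form of the type introduced in \cite{Sh,PS}. Its main new ingredient is a decay estimate for the lattice that is uniform in $\ve$. The difficulty is that the lattice splits the double shear speed into two branches, which cross and are not smooth. We handle this with the stationary set method of Basu, Guo, Zhang and Zorin-Kranich \cite{BGZZ}.

The rest of this section fixes the notation and the model and states the theorem. Section 2 collects the normal form and the decay bounds. The theorem is proved in Section 3, and the lattice decay estimate in the Appendix.

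\subsection{Notation}
Write $\partial=(\partial_t,\nabla)$, $D=-i\nabla$ and $\langle\cdot\rangle=(1+|\cdot|^2)^{1/2}$. For $\xi\ne0$ let $n=\xi/|\xi|$, $\Pi_1=n\otimes n$, $\Pi_2=I-\Pi_1$, and
\[
M_0=c_1|\xi|\Pi_1+c_2|\xi|\Pi_2,\qquad \cL=\partial_t-iM_0(D),
\]
where $c_1>c_2>0$ are the sound speeds. A symbol and its Fourier multiplier are denoted by the same letter. Let $\widetilde\Omega$ be the generators of the simultaneous rotations $u\mapsto O^Tu(Ox)$, and let $S=t\partial_t+x\cdot\nabla$. By $\Gamma^a$ we mean a product of $|a|$ fields from $(\nabla,\widetilde\Omega,S)$, in any order.

Let $\Delta_\lambda$, $\lambda\in2^{\mathbb Z}$, be radial Littlewood--Paley projections to $\lambda/2\le|\xi|\le2\lambda$. For integers $s\ge0$ put
\begin{align*}
\|z\|_{Y^s}&=\sum_\lambda\langle\lambda\rangle^s\|\Delta_\lambda z\|_{L^\infty},\\
\|z\|_{X^s_t}&=\|z\|_{H^s}+\||D|^{-1}z\|_{H^s}+\|xe^{-itM_0}z\|_{H^s}.
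\end{align*}
For $z\in L^2$ we have $\|z\|_{W^{s,\infty}}\lesssim\|z\|_{Y^s}\lesssim\|z\|_{H^{s+2}}$. Smooth homogeneous multipliers of order zero are bounded on $H^s$, $Y^s$ and $X_0^s$.

Let $\Lambda\subset\R^3$ be a lattice with unit cell volume, and let $\mathcal R=-\mathcal R\subset\Lambda\setminus\{0\}$ be a finite generating set. Define $\partial_\ve=(\partial_t,\nabla_\ve)$, where
\[
\nabla_\ve u=\Big(\frac{u(x+\ve\rho)-u(x)}\ve\Big)_{\rho\in\mathcal R},\qquad
\dv_\ve g=\sum_{\rho\in\mathcal R}\frac{g_\rho(x)-g_\rho(x-\ve\rho)}\ve .
\]
With $\|g\|_{\ell^2}^2=\ve^3\sum_{x\in\ve\Lambda}|g(x)|^2$ and $\ve\le1$, we have
\begin{equation}\label{sample}
\|g\|_{\ell^\infty}\le\ve^{-3/2}\|g\|_{\ell^2},\quad \|g\|_{\ell^2}\lesssim\|g\|_{H^2},\quad \|\nabla_\ve g\|_{\ell^2}\lesssim\|\nabla g\|_{H^2}.
\end{equation}
The last two bounds follow from the Sobolev inequality on each cell.

\subsection{The equations of motion}
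The site potential $V$ is smooth near $0\in(\R^3)^{\mathcal R}$. As in \cite{OT,Br}, it has the inversion symmetry $V(g)=V((-g_{-\rho})_\rho)$. Nothing is assumed about $V$ away from $0$. The Cauchy--Born energy is $W(F)=V((F\rho)_\rho)$.

The linearization of \eqref{at} is the harmonic crystal
\begin{equation}\label{harm}
\partial_t^2v^\ve+A_\ve(D)v^\ve=0,\qquad A_\ve(\xi)=\ve^{-2}A(\ve\xi).
\end{equation}
Inversion symmetry means that the right side of \eqref{at} is even in $\ve$. Hence the trigonometric polynomial $A$ is even, real and symmetric, and
\[
A(k)=A_0(k)+G(k)+O(|k|^6),
\]
with $A_0$ quadratic and $G$ quartic. We make four assumptions.
\begin{itemize}
\item[(H1)] \emph{Stability}: $A(k)\ge c\sum_\rho|e^{ik\cdot\rho}-1|^2I$ for some $c>0$.
\item[(H2)] \emph{Isotropic moduli}: $A_0(k)=c_2^2|k|^2I+(c_1^2-c_2^2)k\otimes k$.
\item[(H3)] \emph{Null condition}: $W'''(0)[a\otimes n,a\otimes n,a\otimes n]=0$ if $a\parallel n$ or $a\perp n$.
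\item[(H4)] \emph{Shear dispersion}: $\Pi_2G(n)\Pi_2\ne0$ for every $n\in S^2$.
\end{itemize}
We do not require $W$ to be isotropic beyond (H2).

We next pass to first-order form. A displacement $U$ and a velocity $P$ are encoded by $Z=P+iM_0U$, so that $\nabla U=\nabla M_0^{-1}\im Z$. For $z=\partial_tu+iM_0u$, equation \eqref{cb} becomes
\[
\cL z=N(z):=\dv\Sigma(\nabla u),\qquad \Sigma(F)=W'(F)-W'(0)-W''(0)F .
\]
Write $N(z)=Q(z,z)+N_3(z)$, where $Q$ is symmetric and real-bilinear and $N_3$ is at least cubic.

Equation \eqref{at} makes sense for functions on all of $\R^3$. It reads $\Res(Z)=0$, where
\[
\Res(Z)=\cL Z-\cD Z-N_\ve(Z),\qquad \cD Z=(A_0-A_\ve)U,
\]
and $N_\ve$ is the nonlinear part of the force. Explicitly,
\begin{equation}\label{resparts}
\re\Res(Z)=\partial_tP-\dv_\ve V'(\nabla_\ve U),\qquad \im\Res(Z)=M_0(\partial_tU-P).
\end{equation}
For functions that are small in $Y^5$ we have
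\begin{equation}\label{basic}
\begin{aligned}
&\|\cD Z\|_{H^2}\lesssim\ve^2\|Z\|_{H^5},\qquad \|Q(Z_1,Z_2)\|_{H^2}\lesssim\|Z_1\|_{Y^3}\|Z_2\|_{H^3},\\
&\|N_3(Z_1)-N_3(Z_2)\|_{H^2}\lesssim(\|Z_1\|_{Y^3}+\|Z_2\|_{Y^3})^2\|Z_1-Z_2\|_{H^3},\\
&\|N_\ve(Z)\|_{H^2}+\ve^{-2}\|N_\ve(Z)-N(Z)\|_{H^2}\lesssim\|Z\|_{Y^5}\|Z\|_{H^5}.
\end{aligned}
\end{equation}
For the last line, write each difference quotient as an average of translates of a derivative and apply Taylor's formula in $\ve$. The first-order term vanishes by evenness. The second $\ve$-derivative is at least quadratic and contains at most three derivatives of $\nabla U$.

\subsection{Global approximation theorem}
\begin{thm}\label{main}
Assume {\rm(H1)--(H4)} and let $0<\sigma<1/4$. There are $\delta_0,\ve_0,C>0$, depending only on the crystal and on $\sigma$, with the following property. Let $u_0,u_1$ be Schwartz functions with
\begin{equation}\label{data}
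\sum_{|\beta|\le41}\|\langle x\rangle^{41}\nabla^\beta(u_0,u_1)\|_{L^2}\le\delta\le\delta_0 .
\end{equation}
Then \eqref{cb} has a global smooth solution $u$ with these data, and there is a solution $v$ of $\partial_t^2v+A_0v=0$ such that $\|\partial(u-v)(t)\|_{L^2}\to0$ as $t\to\infty$.

Let $0<\ve\le\ve_0$, and take any initial data for \eqref{at} on $\ve\Lambda$ such that
\[
\eta:=\|\partial_\ve(u^\ve-u)(0)\|_{\ell^2}\le\ve^{3/2+2\sigma}.
\]
Put $\kappa=\ve^{-\sigma}(\delta\ve^2+\eta)$, and let $v^\ve$ solve \eqref{harm} on $\ve\Lambda$ with the initial data of $v$. Then $u^\ve$ exists globally, and for all $t\ge0$
\begin{align}
\|\partial_\ve(u^\ve-u)(t)\|_{\ell^\infty}&\le C\ve^{-3/2}\kappa,\label{m1}\\
\|\partial_\ve(u^\ve-u)(t)\|_{\ell^2}&\le C(\kappa+\delta\ve^2t),\label{m2}\\
\|\partial_\ve(u^\ve-u-v^\ve+v)(t)\|_{\ell^2}&\le C\kappa.\label{m3}
\end{align}
\end{thm}

For $\eta=0$, the bound \eqref{m1} is $O(\ve^{1/2-\sigma})$ and the bound \eqref{m3} is $O(\ve^{2-\sigma})$. The exponent $3/2$ in the condition on $\eta$ cannot be lowered, since moving one atom by a distance $\ve$ gives $\eta\simeq\ve^{3/2}$. The time scale in \eqref{m2} is also sharp.

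\begin{cor}\label{sharp}
Assume in addition that $\Pi_jG(n)\Pi_j$ has rank $j$ for almost every $n$, for $j=1,2$. Let $(u_0,u_1)\ne0$ and $\eta=0$. Then for every $s>0$,
\[
\liminf_{\ve\to0}\|\partial_\ve(u^\ve-u)(s\ve^{-2})\|_{\ell^2}>0 .
\]
\end{cor}

\begin{rem}
Conditions {\rm(H2)} and {\rm(H3)} are real restrictions on the crystal. For isotropic $W$, {\rm(H3)} is the condition of \cite{Ag,Si}, and without it $u$ need not be global \cite{J}. Condition {\rm(H4)} is generic, since its failure imposes three equations on a point of $S^2$. It always holds for stable pair interactions with positive semidefinite force constants $\Phi_\rho$, because then $G(n)=-\frac1{12}\sum(n\cdot\rho)^4\Phi_\rho$ is negative definite. We do not claim that $u^\ve$ itself scatters.
\end{rem}

\begin{rem}
Every smooth $W$ satisfying {\rm(H2)}, {\rm(H3)} and $c_1^2\ne2c_2^2$ comes from an admissible crystal. Take $\Lambda=\mathbb Z^3$, $\mathcal R=\{\pm e_j\}$ and
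\[
V(g)=\frac18\sum_{s\in\{\pm1\}^3}W\big(s_1g_{s_1e_1}\,|\,s_2g_{s_2e_2}\,|\,s_3g_{s_3e_3}\big).
\]
This potential is frame indifferent if $W$ is. One finds
\[
A(k)=A_0(\sin k_1,\sin k_2,\sin k_3)+\sum_j(1-\cos k_j)^2A_0(e_j),
\]
which gives {\rm(H1)}. Moreover,
\[
\Pi_2G(n)\Pi_2=\tfrac14(c_1^2-c_2^2)\,\Pi_2\big(\diag(n_j^4)-\beta I\big)\Pi_2,\qquad \beta=\frac{c_2^2\sum_jn_j^4}{3(c_1^2-c_2^2)}.
\]
If this vanishes, then $\diag(n_j^4)-\beta I=n\otimes p+p\otimes n$ for some $p$. The diagonal entries show that all $n_j\ne0$, and the other entries then give $p=0$. So $n_j^4=\beta=1/9$, which forces $c_1^2=2c_2^2$. An example is $W=\frac\mu2|I+F|^2+h(\det(I+F))$ with $\mu>0$, $0<h''(1)\ne\mu$ and $h'''(1)=0$.
\end{rem}

\section{Preliminaries}
We fix $\gamma=\sigma/6$. Implicit constants depend only on the crystal and on $\gamma$.

\subsection{Null condition}
The following is a version for elasticity of the decomposition of non-resonant forms in \cite{PS}.

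\begin{Lemma}\label{nf}
Let $Q$ be built from a symmetric trilinear form $\mathsf T$ satisfying {\rm(H3)}, in place of $W'''(0)$. There are symmetric real-bilinear operators $B$ and $R$ such that
\begin{gather}
\cL B(z_1,z_2)=Q(z_1,z_2)-R(z_1,z_2)+B(\cL z_1,z_2)+B(z_1,\cL z_2),\label{nf1}\\
\|B(z_1,z_2)\|_{H^s}\lesssim\|z_1\|_{H^s}\|z_2\|_{Y^s},\label{nf2}\\
\|R(z_1,z_2)\|_{H^s}\lesssim\jt^{-1}\big(\|z_1\|_{X_t^{s+1}}\|z_2\|_{Y^{s+1}}+\|z_1\|_{Y^{s+1}}\|z_2\|_{X_t^{s+1}}\big).\label{nf3}
\end{gather}
\end{Lemma}
\begin{proof}
Put $z^\alpha=\Pi_jz$ for $\alpha=c_j$ and $z^\alpha=\Pi_j\bar z$ for $\alpha=-c_j$. Then $(\partial_t-i\alpha|D|)z^\alpha=(\cL z)^\alpha$. The component of $Q$ with speed $\alpha_0\in\{c_1,c_2\}$ is a sum of bilinear multipliers acting on $z_1^{\alpha_1}$ and $z_2^{\alpha_2}$. Let $\xi_1,\xi_2$ be the input frequencies, $\xi_0=\xi_1+\xi_2$ and $n_l=\xi_l/|\xi_l|$. Each symbol has the form $|\xi_0|\mu(n_0,n_1,n_2)$, where $\mu$ is a constant multiple of the trilinear form
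\[
(a_0,a_1,a_2)\mapsto\mathsf T\big[(\Pi a_0)\otimes n_0,(\Pi a_1)\otimes n_1,(\Pi a_2)\otimes n_2\big].
\]
In the $l$-th slot, $\Pi$ is the projection with speed $|\alpha_l|$, evaluated at $n_l$. Thus $\mu$ is a polynomial. Set
\[
\Phi=\alpha_1|\xi_1|+\alpha_2|\xi_2|-\alpha_0|\xi_0|,\qquad \Psi=\alpha_2n_2-\alpha_1n_1 .
\]
We claim that there are smooth functions $\mu_0,\mu_1,\mu_2$ on $(S^2)^3$ with
\begin{equation}\label{ideal}
|\xi_0|\mu=\Phi\mu_0+(|\xi_0|\mu_1+|\xi_2|\mu_2)\cdot\Psi .
\end{equation}
If $|\alpha_1|\ne|\alpha_2|$, this is clear because $|\Psi|\ge c_1-c_2$. If $|\alpha_1|=|\alpha_2|=c$, put $\Xi=c^2n_0-\alpha_0\alpha_1n_1$. Direct computation gives
\[
|\xi_0|\,\Xi=\alpha_1n_1\Phi+\alpha_2|\xi_2|\Psi .
\]
When $\alpha_0\ne c$ we have $|\Xi|\ge c|c-\alpha_0|$, and \eqref{ideal} follows. When $\alpha_0=c$, polarizing (H3) shows that $\mu$ vanishes if $n_l=(\alpha_l/c)n_0$ for $l=1,2$. The vectors $n_l-(\alpha_l/c)n_0$ are linear combinations of $\Xi$ and $\Psi$. Hence $\mu$ is a combination of the components of $\Xi$ and $\Psi$ with polynomial coefficients, and \eqref{ideal} follows again.

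Define $B$ by the symbols $-i\mu_0$ and $R$ by the last term of \eqref{ideal}. Compose both with the output projection, and symmetrize. This gives \eqref{nf1}.

Expand the $\mu_l$ in spherical harmonics of $n_1$ and $n_2$. The coefficients decay rapidly, while the norms of the corresponding multipliers grow polynomially. So we may assume that each $\mu_l$ is a product of functions of $n_0$, $n_1$ and $n_2$. Then \eqref{nf2} is the product rule, and so is \eqref{nf3} for $t\le1$. For $t\ge1$ use
\[
J_\alpha=x+t\alpha D/|D|=e^{it\alpha|D|}xe^{-it\alpha|D|}.
\]
The bilinear operator with symbol $t\Psi$ is $(g_1,g_2)\mapsto g_1J_{\alpha_2}g_2-(J_{\alpha_1}g_1)g_2$. We estimate the factor carrying $J$ in $L^2$-based norms and the other in $L^\infty$-based norms. The factor $|\xi_0|$ or $|\xi_2|$ costs one derivative. This proves \eqref{nf3}.
\end{proof}

\subsection{A weighted decay inequality}
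\begin{Lemma}\label{sob}
For $t\ge1$,
\[
t\|z\|_{Y^0}\lesssim\sum_{|b|\le2}\|\widetilde\Omega^bz\|_{H^1}+\|x\cdot\nabla(e^{-itM_0}z)\|_{H^1}.
\]
\end{Lemma}
\begin{proof}
Let $g=\Delta_\lambda\Pi_jz$. The Sobolev inequality on spheres and an integration in $|x|$ give, as in \cite{Si},
\[
|x|^2|g(x)|^2\lesssim\sum_{|b|\le2}\|\widetilde\Omega^bg\|_{L^2}\|\nabla\widetilde\Omega^bg\|_{L^2}\lesssim\lambda\sum_{|b|\le2}\|\widetilde\Omega^bg\|_{L^2}^2 .
\]
We use this for $|x|\ge c_jt/2$. For $|x|\le c_jt/2$, write $g=e^{itc_j|D|}f$ and integrate by parts once in $|\xi|$. The radial derivative of the phase is at least $c_jt/2$, so
\[
t|g(x)|\lesssim\lambda^{1/2}(\|f\|_{L^2}+\|x\cdot\nabla f\|_{L^2}).
\]
Now sum over $\lambda$ and $j$.
\end{proof}

\subsection{Continuum bound}
For isotropic $W$, global existence and scattering are due to \cite{Ag,Si,Z}. We need general $W$, a nearly optimal rate, and weighted bounds on the scattering data, so we give a proof.

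\begin{proposition}\label{cont}
If \eqref{data} holds with $\delta$ small, then $u$ is global, and there is $f^+$ such that
\begin{gather}
\|z\|_{H^{10}}+\jt\|z\|_{Y^{10}}\lesssim\delta,\qquad
\|z-e^{itM_0}f^+\|_{H^{10}}\lesssim\delta\jt^{-1+2\gamma},\label{c1}\\
\sum_{|\beta|\le2}\lambda^{|\beta|}\|\nabla_\xi^\beta\widehat{f^+}\|_{L^2(\lambda/2\le|\xi|\le2\lambda)}\lesssim\delta\min(\lambda^{1-2\gamma},\lambda^{-30}).\label{c2}
\end{gather}
\end{proposition}
\begin{proof}
By the standard local theory \cite{HKM} and weighted energy estimates, a local solution exists in the Schwartz class. It continues as long as $\|\partial u\|_{W^{1,\infty}}$ stays small. Let $z_a=\Gamma^az$, and let $u_a$ be defined in the same way with $S-1$ in place of $S$. Then $z_a=\partial_tu_a+iM_0u_a$. Put
\[
E_l=\sum_{|a|\le l}\|z_a\|_{L^2},\qquad \cY_l=\sum_{|a|\le l}\|z_a\|_{Y^0}.
\]
We assume $\cY_{20}\le C_*\delta\jt^{-1}$ on a time interval, with $C_*^2\delta$ small. The constants below do not depend on $C_*$.

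Translations and the scaling $u\mapsto\ell^{-1}u(\ell t,\ell x)$ preserve \eqref{cb}. A simultaneous rotation replaces $W$ by $W(O\cdot O^T)$, which preserves $A_0$ and (H3). Differentiating along these transformations gives $\cL z_a=\dv\Sigma_a$. Here $\Sigma_a$ is a sum of products of at least two factors $\nabla u_b$, of total order at most $|a|$, with smooth functions of $\nabla u$ as coefficients. The quadratic part of $\dv\Sigma_a$ is a sum of forms $Q(z_b,z_c)$ to which Lemma \ref{nf} applies. In each product at most one factor has order above $20$. Hence
\begin{equation}\label{src}
\begin{aligned}
\||D|^{-1}\cL z_a\|_{L^2}&\lesssim\cY_{20}E_{|a|}&&(|a|\le40),\\
\|\cL z_a\|_{L^2}&\lesssim\cY_{20}E_{|a|+1}&&(|a|\le39).
\end{aligned}
\end{equation}
For $|a|=40$, the only term of $\Sigma_a$ that contains $u_a$ is $\Sigma'(\nabla u)\nabla u_a$, and $\Sigma'$ is symmetric. We add $\int\Sigma'(\nabla u)\nabla u_a\cdot\nabla u_a\,dx$ to $\|z_a\|_{L^2}^2$. This yields an energy comparable to $E_{40}^2$ whose time derivative is $O(\cY_{20}E_{40}^2)$. By Gronwall's inequality and \eqref{src},
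\begin{equation}\label{top}
E_{40}+\sum_{|a|\le40}\||D|^{-1}z_a\|_{L^2}\lesssim\delta\jt^\gamma .
\end{equation}

The profile $f_a=e^{-itM_0}z_a$ satisfies
\begin{equation}\label{prof}
x\cdot\nabla f_a=e^{-itM_0}Sz_a-t\partial_tf_a=e^{-itM_0}(Sz_a-t\cL z_a),
\end{equation}
and $\widetilde\Omega$ commutes with $M_0$. We combine this with \eqref{src}, with Lemma \ref{sob} (or the Sobolev inequality if $t\le1$), and with $|\xi||\nabla\hat f|\le|\xi\cdot\nabla\hat f|+|\xi\wedge\nabla\hat f|$. The result is
\begin{equation}\label{conv}
\cY_l\lesssim\jt^{-1}E_{l+3}\quad(l\le37),\qquad \|z_a\|_{X^1_t}\lesssim\delta\jt^\gamma\quad(|a|\le39).
\end{equation}

For $|a|\le36$ let $y_a=z_a-\sum B(z_b,z_c)$, with one term for each quadratic form in $\cL z_a$. By \eqref{nf1}, $\cL y_a$ consists of terms $R(z_b,z_c)$, terms $B(\cL z_b,z_c)$, and cubic terms. Lemma \ref{nf} and \eqref{src}--\eqref{conv} give
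\[
\|y_a-z_a\|_{L^2}+\jt\|\cL y_a\|_{L^2}\lesssim\delta^2\jt^{-1+2\gamma}.
\]
Thus $E_{36}\lesssim\delta$, and then $\cY_{33}\lesssim\delta\jt^{-1}$ by \eqref{conv}. For large $C_*$ this closes the bootstrap. We also obtain limits $f_a^+$ with
\begin{equation}\label{rate}
\|f_a(t)-f_a^+\|_{L^2}\lesssim\delta^2\jt^{-1+2\gamma}\qquad(|a|\le36).
\end{equation}
Taking $f^+=f_0^+$ proves \eqref{c1}.

Now average \eqref{prof} over $T\le t\le eT$ with respect to $dt/t$ and let $T\to\infty$. The term $t\partial_tf_a$ disappears. So $f_a^+$ is $\Gamma^af^+$ with $S$ replaced by $x\cdot\nabla$. The bound $E_{36}\lesssim\delta$ then gives \eqref{c2} for $\lambda\ge1$. For $\lambda\le1$, use \eqref{top} and \eqref{rate} at $t=1/\lambda$.
\end{proof}

\subsection{Lattice dispersive bound}
Let $M_\ve=A_\ve^{1/2}$, and let $k_0>0$ be small. For $|k|\le4k_0$, the matrix $|k|^{-2}A(k)$ is an analytic function of $(|k|^2,k/|k|)$. Its spectrum consists of two groups, near $c_1^2$ and near $c_2^2$. Let $\Pi_j^\ve(\xi)$ be the corresponding projections of $M_\ve(\xi)$. For $\ve|\xi|\le4k_0$,
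\begin{equation}\label{theta}
\Theta_j:=(M_\ve-c_j|\xi|)\Pi_j^\ve=\ve^2|\xi|^3\theta_j(\ve^2|\xi|^2,n),\qquad
\theta_j(0,n)=\frac{\Pi_jG(n)\Pi_j}{2c_j},
\end{equation}
with $\theta_j$ analytic. In the same way, $\Pi_j^\ve-\Pi_j$ and $M_0M_\ve^{-1}-I$ are equal to $\ve^2|\xi|^2$ times analytic functions of $(\ve^2|\xi|^2,n)$.

\begin{Lemma}\label{disp}
Let $k_0$ be sufficiently small, and let $t>0$.

{\rm(i)} If $\ve\lambda\le k_0$, then
\[
\|e^{itM_\ve}\Delta_\lambda g\|_{L^\infty}\lesssim\lambda^2t^{-1}\big(1+\ve\lambda\log(2+\lambda t)\big)\|\Delta_\lambda g\|_{L^1}.
\]

{\rm(ii)} There is $K_0$ with the following property. For each small $\tau>0$ there is a function $0\le\chi_\tau\le1$, equal to $1$ on $\{|k|\le k_0\}$ outside a set of measure $O(\tau)$, such that
\[
\sup_x\Big|\int e^{ix\cdot k}e^{it\sqrt{A(k)}}\chi_\tau(k)\,dk\Big|\lesssim\tau^{-K_0}t^{-3/2}.
\]
\end{Lemma}
The proof is in the Appendix.

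\section{Proof of Theorem \ref{main}}
Put $T_1=\ve^{-2}$ and $T_2=\ve^{-K}$, where $K=22K_0+12$. Define
\begin{gather*}
f=\sum_{\ve^2\le\lambda\le k_0/(2\ve)}\Delta_\lambda f^+,\qquad \zeta=e^{itM_\ve}f,\\
h_0=e^{itM_0}f,\qquad h_\ve=\re\zeta+iM_0M_\ve^{-1}\im\zeta,\qquad d=h_\ve-h_0 .
\end{gather*}
Then $\cL h_0=0$ and $\cL h_\ve=\cD h_\ve$. In other words, $h_\ve$ encodes a solution of \eqref{harm}. The theorem rests on the following construction.

\begin{proposition}\label{app}
There is a function $Z$ on $[0,\infty)$, of class $C^1$ with values in $H^2$ except for jumps $[Z]$ at $T_1$ and $T_2$, such that
\begin{gather}
\|Z\|_{Y^5}\lesssim\delta\jt^{-1},\qquad\int_0^\infty\|Z\|_{Y^5}\,dt\lesssim\delta\log(1/\ve),\label{a1}\\
\|(Z-z)(0)\|_{H^2}+\sum_{j=1,2}\|[Z](T_j)\|_{H^2}+\int_0^\infty\|\Res(Z)\|_{H^2}\,dt\lesssim\delta\ve^{2-5\gamma},\label{a2}\\
\|Z-z\|_{Y^0}\lesssim\delta\ve^2,\qquad\|Z-z-d\|_{H^2}\lesssim\delta\ve^{2-4\gamma}.\label{a3}
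\end{gather}
\end{proposition}
In the proof we abbreviate $H^{10},Y^{10},X_t^{10}$ to $H,Y,X$.

\subsection{Estimates for the free waves}
From \eqref{c2} we get
\begin{equation}\label{f}
\begin{gathered}
\|f\|_{H^{20}}\lesssim\delta,\qquad\|f\|_{X_0^{20}}\lesssim\delta\ve^{-4\gamma},\qquad\|f-f^+\|_H\lesssim\delta\ve^{2-4\gamma},\\
\|\Delta_\lambda f\|_{L^1}\lesssim\delta\lambda^{-3/2}\min(\lambda^{1-2\gamma},\lambda^{-30}).
\end{gathered}
\end{equation}
The last bound follows from $\|g\|_{L^1}\lesssim\|\hat g\|_{H^2}$ after rescaling to $\lambda=1$. By \eqref{c1},
\begin{equation}\label{zh}
\|z-h_0\|_H\lesssim\delta\jt^{-1+2\gamma}+\delta\ve^{2-4\gamma}.
\end{equation}

\begin{Lemma}\label{free}
For all $t\ge0$,
\begin{gather*}
\|h_0\|_H+\|h_\ve\|_H\lesssim\delta,\qquad \|h_0\|_X\lesssim\delta\ve^{-4\gamma},\\
\|d\|_H\lesssim\delta\ve^2\jt,\qquad\|d\|_X\lesssim\delta\ve^{2-4\gamma}\jt .
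\end{gather*}
Moreover, $\|h_0\|_Y+\|h_\ve\|_Y\lesssim\delta\jt^{-1}$ for $t\le T_2$, and $\|d\|_Y\lesssim\delta\ve^2$ for $t\le T_1$.
\end{Lemma}
\begin{proof}
The first line follows from \eqref{f}. The decay of $h_0$ and $h_\ve$ follows from \eqref{f} and Lemma \ref{disp}(i), because $\ve\log(2+T_2/\ve)\lesssim1$. Next,
\begin{equation}\label{dform}
d=\sum_{j=1,2}e^{itc_j|D|}m_jf+i(M_0M_\ve^{-1}-I)\im\zeta,\qquad m_j=e^{it\Theta_j}\Pi_j^\ve-\Pi_j .
\end{equation}
For a symmetric matrix function $\Theta$ we have $|\nabla e^{it\Theta}|\lesssim t|\nabla\Theta|$. So $m=m_j$ satisfies
\begin{equation}\label{symb}
|m|+|\xi||\nabla m|\lesssim\ve^2\jt\langle\xi\rangle^3 .
\end{equation}
If $\{j,j'\}=\{1,2\}$, then
\[
e^{-itM_0}e^{itc_j|\xi|}m_j=\Pi_jm_j+e^{it(c_j-c_{j'})|\xi|}\Pi_{j'}\Pi_j^\ve e^{it\Theta_j}.
\]
This symbol also satisfies \eqref{symb}, since $\Pi_{j'}\Pi_j^\ve=O(\ve^2|\xi|^2)$. So do the symbols $e^{-itM_0}(M_0M_\ve^{-1}-I)e^{\pm itM_\ve}$. Together with \eqref{f}, this gives the $H$ and $X$ bounds on $d$.

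For $t\le T_1$ and $|\beta|\le2$ we have $|\xi|^{|\beta|}|\nabla^\beta m_j|\lesssim\ve^2\jt\langle\xi\rangle^6$. Hence $\Delta_\lambda m_jf$ obeys the $L^1$ bound in \eqref{f} with the extra factor $\ve^2\jt\langle\lambda\rangle^6$. The dispersive estimate for $e^{itc_j|D|}$, or Bernstein's inequality if $t\le1$, now bounds the sum in \eqref{dform} by $C\delta\ve^2$ in $Y$. The remaining term is $O(\ve^2\|f\|_{H^{14}})$ in $Y$.
\end{proof}

\subsection{Residual estimates}
We now prove Proposition \ref{app}. Let $b_0=B(h_0,h_0)$ and $b_\ve=B(h_\ve,h_\ve)$. For $t\le T_2$, Lemmas \ref{nf} and \ref{free} give
\begin{equation}\label{b}
\|b_0\|_H+\|b_\ve\|_H\lesssim\delta^2\jt^{-1},\qquad\|B(\cD h_\ve,h_\ve)\|_{H^2}\lesssim\delta^2\ve^2\jt^{-1}.
\end{equation}

\medskip\noindent\textbf{On the interval $0\le t\le T_1$.} Set
\[
Z=z+d+b,\qquad b=b_\ve-b_0=B(d,h_\ve+h_0).
\]
On this interval $\ve^2\lesssim\jt^{-1}$. Therefore
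\begin{gather*}
\|b\|_H\lesssim\delta^2\ve^2,\qquad\|z-h_0\|_H\lesssim\delta\ve^{-4\gamma}\jt^{-1},\\
\|h_\ve\|_X\lesssim\delta\ve^{-4\gamma},\qquad\|Z\|_{Y^5}\lesssim\delta\jt^{-1}.
\end{gather*}
By \eqref{nf1},
\begin{align*}
\Res(Z)={}&-\cD(z-h_0+b)-R(d,h_\ve+h_0)+2B(\cD h_\ve,h_\ve)\\
&-Q\big(d,2(z-h_0)+b\big)-Q(b,Z+z)\\
&+\big(N_3(z)-N_3(Z)\big)+\big(N(Z)-N_\ve(Z)\big).
\end{align*}
For the term with $R$, \eqref{nf3} and Lemma \ref{free} give
\[
\|R(d,h_\ve+h_0)\|_{H^2}\lesssim\jt^{-1}\big(\delta\ve^{2-4\gamma}\jt\cdot\delta\jt^{-1}+\delta\ve^2\cdot\delta\ve^{-4\gamma}\big).
\]
In the two terms with $Q$, we place $d$ and $Z+z$ in $Y^3$. The difference of the cubic terms is $O(\delta^2\jt^{-2}\cdot\delta\ve^2\jt)$. The other terms are covered by \eqref{basic} and \eqref{b}. Altogether,
\begin{equation}\label{res}
\|\Res(Z)\|_{H^2}\lesssim\delta\ve^{2-4\gamma}\jt^{-1}.
\end{equation}
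Also $\|(Z-z)(0)\|_H\lesssim\delta\ve^2$, and \eqref{a3} holds on this interval.

\medskip\noindent\textbf{On the interval $T_1<t\le T_2$.} Set $Z=h_\ve+b_\ve$. Again $\|Z\|_{Y^5}\lesssim\delta t^{-1}$, and
\begin{align*}
\Res(Z)={}&-R(h_\ve,h_\ve)+2B(\cD h_\ve,h_\ve)-\cD b_\ve-Q(b_\ve,Z+h_\ve)\\
&-N_3(Z)+\big(N(Z)-N_\ve(Z)\big).
\end{align*}
Here $\|h_\ve\|_X\lesssim\delta\ve^{2-4\gamma}t$, so the first term is $O(\delta^2\ve^{2-4\gamma}t^{-1})$ in $H^2$. The others are $O(\delta\ve^2t^{-1}+\delta t^{-2})$, and $t^{-1}\le\ve^2$. Thus \eqref{res} holds here too. The jump at $T_1$ is $h_0+b_0-z$, and $Z-z-d=h_0+b_\ve-z$. Both are $O(\delta\ve^{2-4\gamma})$ in $H$ by \eqref{zh} and \eqref{b}.

\medskip\noindent\textbf{On the interval $t>T_2$.} Take $\tau=\ve^{11}$ and $\zeta^\sharp=\chi_\tau(\ve D)\zeta$. Set
\[
Z=\re\zeta^\sharp+iM_0M_\ve^{-1}\im\zeta^\sharp .
\]
Then $\Res(Z)=-N_\ve(Z)$. Since $f$ has no frequencies below $\ve^2/2$, \eqref{f} gives
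\[
\|\langle\xi\rangle^{10}\hat f\|_{L^\infty}\lesssim\sum_\lambda\langle\lambda\rangle^{10}\|\Delta_\lambda f\|_{L^1}\lesssim\delta\ve^{-2}.
\]
The discarded frequencies have measure $O(\ve^{-3}\tau)=O(\ve^8)$. Hence $\|Z-h_\ve\|_H\lesssim\delta\ve^2$. Rescaling Lemma \ref{disp}(ii), we get
\[
\|Z\|_Y\lesssim\ve^{-3}\tau^{-K_0}(t/\ve)^{-3/2}\,\delta\ve^{-2}\le\delta\ve^2T_2^{1/2}t^{-3/2}.
\]
By \eqref{basic}, both $\|Z\|_Y$ and $\|\Res(Z)\|_{H^2}$ have integral $O(\delta\ve^2)$ over $(T_2,\infty)$. The jump at $T_2$ and the difference $Z-z-d$ are $O(\delta\ve^{2-4\gamma})$ in $H$, by \eqref{zh} and \eqref{b}.

\medskip
For $t>T_1$, both $Z$ and $z$ are $O(\delta\ve^2)$ in $Y^0$, so \eqref{a3} holds for all $t$. Finally, $\log T_2=K\log(1/\ve)$. This gives \eqref{a1}, and integrating \eqref{res} gives \eqref{a2}. Proposition \ref{app} is proved.

\subsection{Conclusion of the proof}
Let $(U,P)$ be the pair encoded by $Z$, restricted to $\ve\Lambda$. Equation \eqref{at} is an ordinary differential equation in the space where $\partial_\ve u^\ve\in\ell^2$. Its solution continues as long as this norm is bounded and $\|\nabla_\ve u^\ve\|_{\ell^\infty}$ is small. Put
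\[
w=u^\ve-U,\qquad p=\partial_tu^\ve-P,\qquad e=\|p\|_{\ell^2}+\|\nabla_\ve w\|_{\ell^2},
\]
and define the relative energy
\[
\mathcal H=\frac12\|p\|_{\ell^2}^2+\ve^3\sum_{\ve\Lambda}\big[V(\nabla_\ve u^\ve)-V(\nabla_\ve U)-V'(\nabla_\ve U)\nabla_\ve w\big].
\]
Assume that $\|\nabla_\ve w\|_{\ell^\infty}\le r_0$ on a time interval, where $r_0$ is a small constant. By (H1) and Plancherel's theorem,
\[
\ve^3\sum V''(0)[\nabla_\ve w,\nabla_\ve w]\gtrsim\|\nabla_\ve w\|^2_{\ell^2}.
\]
Here we use that finitely supported functions are dense modulo constants \cite{OT}. For small $r_0$ and $\delta$ it follows that $\mathcal H\simeq e^2$.

Let $r_1=\partial_tU-P$ and $r_2=\partial_tP-\dv_\ve V'(\nabla_\ve U)$. Summation by parts gives
\begin{align*}
\frac{d\mathcal H}{dt}={}&\ve^3\sum\big[V'(\nabla_\ve u^\ve)-V'(\nabla_\ve U)-V''(\nabla_\ve U)\nabla_\ve w\big]\cdot\nabla_\ve P\\
&-\ve^3\sum\big(V''(\nabla_\ve U)[\nabla_\ve w,\nabla_\ve r_1]+r_2\cdot p\big).
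\end{align*}
By \eqref{sample} and \eqref{resparts},
\[
\Big|\frac{d\mathcal H}{dt}\Big|\lesssim\|Z\|_{Y^1}e^2+\|\Res(Z)\|_{H^2}\,e .
\]
At $T_1$ and $T_2$ the quantity $e$ changes by at most $C\|[Z]\|_{H^2}$. Gronwall's inequality and \eqref{a1}--\eqref{a2} yield
\begin{equation}\label{e}
e(t)\lesssim\ve^{-C\delta}(\eta+\delta\ve^{2-5\gamma})\le\kappa,
\end{equation}
provided that $C\delta_0\le\gamma$. By \eqref{sample},
\[
\|\nabla_\ve w\|_{\ell^\infty}\lesssim\ve^{-3/2}\kappa\le\ve^{1/2-\sigma}+\ve^\sigma .
\]
For small $\ve_0$ this improves the assumed bound to $r_0/2$, and the assumed bound also survives the two jumps. Hence $u^\ve$ is global and \eqref{e} holds for all $t\ge0$.

Estimate \eqref{m1} follows from \eqref{e} and the first bound in \eqref{a3}. Estimate \eqref{m2} follows from \eqref{e}, the second bound in \eqref{a3}, and $\|d\|_H\lesssim\delta\ve^2\jt$.

Let $v$ be the linear wave encoded by $e^{itM_0}f^+$. By \eqref{f} and Lemma \ref{free}, both $e^{itM_0}f^+-h_0$ and $f^+-h_\ve(0)$ are $O(\delta\ve^{2-4\gamma})$ in $H^2$. The energy of \eqref{harm} is conserved, and it is coercive by (H1). Therefore $v^\ve-v$ differs from the pair encoded by $d$ by $O(\delta\ve^{2-4\gamma})$ in the lattice energy norm, for all $t$. Together with \eqref{e} and \eqref{a3}, this gives \eqref{m3} and proves Theorem \ref{main}.

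\begin{proof}[Proof of Corollary \ref{sharp}]
Up to $o(1)$, the norm in question is the lattice energy norm of the pair encoded by $d$. Since $\hat d$ is supported in $|\xi|\le k_0/\ve$, that norm is comparable to $\|\hat d\|_{L^2}$. At $t=s\ve^{-2}$, formulas \eqref{theta} and \eqref{dform} and dominated convergence give
\[
\|\hat d\|_{L^2}^2\to\sum_{j=1,2}\big\|\big(e^{is|\xi|^3\theta_j(0,n)}-I\big)\Pi_j\widehat{f^+}\big\|_{L^2}^2 .
\]
By the rank assumption, $e^{is|\xi|^3\theta_j(0,n)}-I$ is invertible on the range of $\Pi_j$ for almost every $\xi$. The conserved energy of \eqref{cb} is comparable to $\|z\|_{L^2}^2$, so $f^+\ne0$. The limit is therefore positive.
\end{proof}

\appendix
\section{Proof of Lemma \ref{disp}}
We use the following facts about globally subanalytic sets and functions. This class contains the restrictions of analytic functions to compact boxes. It is closed under algebraic operations, composition and differentiation, and it contains the eigenvalues and spectral projections of any symmetric matrix function in the class.
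\begin{itemize}
\item[(F1)] In a globally subanalytic family of subsets of $\R$, the number of connected components is bounded \cite{DM}.
\item[(F2)] The integral over a fixed bounded set of a bounded globally subanalytic function with parameters is definable in the o-minimal structure $\R_{\rm an,exp}$ \cite{CM,DMM}. As a function of one parameter, it is therefore monotone on each of a bounded number of intervals, uniformly in the other parameters.
\item[(F3)] Let $\mathcal N$ be a closed nowhere dense subanalytic subset of a compact ball. Its $\tau$-neighborhood has measure $O(\tau)$ \cite{YC}. A globally subanalytic function that is continuous on the rest of the ball is bounded by a negative power of the distance to $\mathcal N$ \cite{DM}.
\end{itemize}

\medskip\noindent\textbf{Proof of (i).} Put $\epsilon=\ve\lambda\le k_0$ and $\mathcal A=\{1/2\le|\xi|\le2\}$. Since $M_\ve(\lambda\xi)=\lambda M_\epsilon(\xi)$, it suffices to show that for $t\ge2$ and $q\in\R^3$,
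\[
\Big|\int_{\mathcal A}a\,e^{it\phi}\,d\xi\Big|\lesssim t^{-1}(1+\epsilon\log t),\qquad\phi=q\cdot\xi+\omega(\xi).
\]
Here $\omega$ is one of the three ordered eigenvalues of $M_\epsilon$, and $a$ is an entry of its spectral projection divided by the multiplicity.

We first argue as in \cite{BGZZ}. Let $h=1/t$, $E_\beta=\{\xi\in\mathcal A:\beta\le\phi\le\beta+h\}$ and $I(\beta)=\int_{E_\beta}a\,d\xi$. By Fubini's theorem,
\[
\int_\R e^{it\beta}I(\beta)\,d\beta=\frac{1-e^{-i}}{it}\int_{\mathcal A}a\,e^{it\phi}\,d\xi .
\]
By (F2), applied with the parameters $(\epsilon,q,h,\beta)$, the total variation of $I$ is $O(\sup|I|)$. So the left side is $O(t^{-1}\sup_\beta|E_\beta|)$, and it remains to prove
\begin{equation}\label{level}
|E_\beta|\lesssim h\big(1+\epsilon\log(1/h)\big).
\end{equation}

We shall use one consequence of (F1). Consider the part of $E_\beta$ that lies in a box and on which $|\nabla\phi|\ge\mu$. Its measure is
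\begin{equation}\label{lines}
\lesssim(h/\mu)\times(\text{area of the largest face of the box}).
\end{equation}
Indeed, the subset where $|\partial_i\phi|\ge\mu/2$ meets each line parallel to $e_i$ in boundedly many intervals, each of length at most $2h/\mu$. The same holds in the coordinates introduced below.

By \eqref{theta}, $\omega=c|\xi|+\epsilon^2\vartheta$, where $c\in\{c_1,c_2\}$ and $\vartheta$ is uniformly Lipschitz. Choose axes so that $q=-|q|e_3$. We have $|q+cn|\ge c/2$ unless
\[
c/2\le|q|\le2c,\qquad n=(y,\sqrt{1-|y|^2}),\qquad|y|\le1/2 .
\]
By \eqref{lines}, we need only consider this case. In the coordinates $r=|\xi|$ and $y$,
\[
\phi=\phi_0+\epsilon^2\vartheta,\qquad\phi_0=r\big(c-|q|\sqrt{1-|y|^2}\big).
\]
If $C_1$ is large and $|y|\ge C_1\epsilon^2$, then $\partial\phi/\partial|y|\gtrsim|y|$. Polar coordinates in $y$ show that this region contributes $O(h)$. There remains the cylinder
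\[
\mathcal C=\{|y|\le C_1\epsilon^2,\ 1/2\le r\le2\}.
\]
Its measure is $O(\epsilon^4)$, so we may assume $h<\epsilon^4$.

If $\phi$ is uniformly convex in $y$ on $\mathcal C$, then polar coordinates about the minimum point of each slice again give $O(h)$. This covers the pressure branch, for which $\vartheta$ is smooth.

For the shear branches, choose a smooth orthonormal frame of the range of $\Pi_2^\epsilon$. In this frame
\[
\epsilon^{-2}\Theta_2=\begin{pmatrix}m+p_1&p_2\\p_2&m-p_1\end{pmatrix},\qquad(m,p)=r^3(m^0,p^0)(y)+O(\epsilon^2)\ \text{ in }C^2 .
\]
Thus $\vartheta=m\pm|p|$, and (H4) gives $|m^0|+|p^0|\gtrsim1$. For $\nu\in S^1$ put
\[
F_\nu=\phi_0+\epsilon^2(m-p\cdot\nu).
\]
Each $F_\nu$ is uniformly convex in $y$, and hence so is the upper branch $\max_\nu F_\nu$.

Now let $\phi=\min_\nu F_\nu$ be the lower branch. Suppose first that $|p^0(0)|\ge C_2\epsilon^2$, with $C_2$ large. Then $|p|\gtrsim C_2\epsilon^2$ on $\mathcal C$, so $\epsilon^2|\nabla_y^2|p||\lesssim\epsilon^2+C_2^{-1}$. Again $\phi$ is uniformly convex in $y$.

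Suppose finally that $|p^0(0)|<C_2\epsilon^2$. For small $k_0$, the function $m^0$ has a fixed sign on $\mathcal C$, with $|m^0|\gtrsim1$, and $|\partial_r^2p|\lesssim\epsilon^2$ there. Use the variables $w=(y,\epsilon r)$. On $\mathcal C$,
\[
\nabla_w^2F_\nu=\diag(r|q|,r|q|,6rm^0)+O(\epsilon),\qquad|\nabla_wF_\nu-\nabla_wF_{\nu'}|\lesssim\epsilon^2|\nu-\nu'| .
\]
Since $\mathcal C$ is convex, the first relation gives $|\nabla_wF_\nu(w)-\nabla_wF_\nu(w')|\gtrsim|w-w'|$. Wherever $\phi$ is differentiable, $\nabla_w\phi=\nabla_wF_\nu$ for a minimizing $\nu$. For $\mu\le\epsilon^2$, take a $\mu\epsilon^{-2}$-net in $S^1$. We conclude that $\{|\nabla_w\phi|\le\mu\}$ is covered by $O(\epsilon^2/\mu)$ cubes of side $O(\mu)$.

We can now bound the $w$-measure of $E_\beta\cap\mathcal C$ in three parts.
\begin{itemize}
\item The set $\{|\nabla_w\phi|\le\sqrt h\}$ has measure $O(\epsilon^2h)$, by the covering.
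\item For dyadic $\mu$ between $\sqrt h$ and $\epsilon^2$, the part where $\mu/2<|\nabla_w\phi|\le\mu$ has measure $O\big((\epsilon^2/\mu)\mu^2(h/\mu)\big)=O(\epsilon^2h)$, by \eqref{lines}.
\item The part where $|\nabla_w\phi|\ge\epsilon^2$ has measure $O(\epsilon h)$, by \eqref{lines}, since $\mathcal C$ lies in a box with sides $O(\epsilon^2)$, $O(\epsilon^2)$ and $O(\epsilon)$.
\end{itemize}
Summing and dividing by the Jacobian $\epsilon$ proves \eqref{level}.

\medskip\noindent\textbf{Proof of (ii).} We remove a neighborhood of the degenerate frequencies, as in \cite{DKS}, and keep track of the constants. We work in the ball $|k|\le2k_0$. Let $\mathcal N_1$ be the set where the number of distinct eigenvalues of $A$ is not maximal. It is the zero set of a nontrivial analytic function, and it contains $0$. Off $\mathcal N_1$, the eigenvalues $\omega$ of $\sqrt A$ and their projections are analytic. Let $\mathcal N$ be the union of $\mathcal N_1$ and the sets $\{\det\nabla^2\omega=0\}$. It is closed and subanalytic.

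We claim that $\mathcal N$ is nowhere dense. Otherwise some $\nabla^2\omega$ has constant rank less than $3$ on an open set. The level sets of $\nabla\omega$ are then locally affine \cite{HN}, so $\omega(k+sn)=\omega(k)+\alpha s$ along some segment. By analyticity,
\[
\det\big(A(k+sn)-(\omega(k)+\alpha s)^2I\big)=0\qquad\text{for all }s\in\R .
\]
Since $A$ is bounded, $\alpha=0$. So $A$ has an eigenvalue of size $O(k_0^2)$ at every point of a line that meets the ball. This line crosses a fixed small sphere $|k|=k_1$, on which $A\gtrsim k_1^2$. For $k_0\ll k_1$ this is a contradiction.

By (F3), at distance at least $\tau$ from $\mathcal N$, the inverse Hessians and the derivatives up to order three of the eigenvalues and projections are $O(\tau^{-K_1})$ for some $K_1$. Take a smooth partition of unity subordinate to balls of radius $\tau^{3K_1+1}$. Let $\chi_\tau$ be the sum of those pieces whose balls meet $\{|k|\le k_0\}$ and lie at distance at least $\tau$ from $\mathcal N$. By (F3), the exceptional set has measure $O(\tau)$.

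On each of these balls, $|\nabla\omega(k)-\nabla\omega(k')|\gtrsim\tau^{K_1}|k-k'|$. If $k_*$ minimizes $|x/t+\nabla\omega|$ on the ball, then
\[
|x/t+\nabla\omega(k)|\gtrsim\tau^{K_1}|k-k_*| .
\]
We estimate the region $|k-k_*|\le t^{-1/2}$ by its volume and integrate by parts twice in the rest. This gives $O(\tau^{-K_2}t^{-3/2})$ for some $K_2$. The number of balls is bounded by a power of $1/\tau$, and (ii) follows.

\end{document}
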